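\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Kind}{K_3^{\mathrm{ind}}}
\newcommand\prebloch{{\mathcal P}}
\newcommand\bloch{{\mathcal B}}
\newcommand\eprebloch{{\widehat\prebloch}}
\newcommand\ebloch{{\widehat\bloch}}
\newcommand\calK{{\mathcal K}}
\newcommand\calL{{\mathcal L}}
\newcommand\calO{{\mathcal O}}
\newcommand\calQ{{\mathcal Q}}
\newcommand\calT{{\mathcal T}}
\newcommand\asq{{\widetilde\Lambda^2}}
\newcommand\Cbar{{\overline C}}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
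\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Extended Bloch group and indecomposable $K_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the extended Bloch group of any field with at least four
elements, and of any local ring with infinite residue field, is naturally
isomorphic to indecomposable $K_3$. The isomorphism comes from an algebraic
substitute for the Rogers dilogarithm, which identifies the extended
pre-Bloch group with a relative $K_2$ of a group ring. Over $\C$ the
extended Bloch group is also the third homology of $\SL(2,\C)$. We show that
this fails for other fields, even after passing to coinvariants, and already
for $\Q$. This answers a question of Suslin in the negative.
\end{abstract}
\maketitle

\section{Introduction}

The extended Bloch group is obtained from the Bloch group by keeping track
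of logarithms. We use Zickert's algebraic form of the definition
\cite{zickert}, but we allow rings, and we do not ask the kernel of the
exponential to be infinite cyclic. Rings are commutative, and homology is
that of discrete groups with integer coefficients. For an abelian group $M$
put $\asq M=M\otimes M/\langle a\otimes b+b\otimes a\rangle$.

\begin{definition}\label{def}
Let $A$ be a ring and $\exp\colon E\to A^*$ a homomorphism of abelian
groups. A \emph{flattening} is a pair $(e,f)\in E\times E$ with
$\exp e+\exp f=1$. The \emph{extended pre-Bloch group} $\eprebloch_E(A)$ has
a generator $[e,f]$ for each flattening, and a \emph{lifted five term
relation} $\sum_{i=0}^4(-1)^i[e_i,f_i]=0$ for each five flattenings with
\begin{equation}\label{five}
\begin{gathered}
e_2=e_1-e_0,\qquad e_3=e_1-e_0-f_1+f_0,\qquad f_3=f_2-f_1,\\
e_4=f_0-f_1,\qquad f_4=f_2-f_1+e_0.
\end{gathered}
\end{equation}
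The \emph{extended Bloch group} $\ebloch_E(A)$ is the kernel of
\begin{equation*}
\nu\colon\eprebloch_E(A)\to\asq E,\qquad [e,f]\mapsto e\wedge f.
\end{equation*}
\end{definition}

(Substituting (\ref{five}) shows that $\nu$ is well defined.) For $E=A^*$
these are the classical groups $\prebloch(A)$ and $\bloch(A)$.

The case $A=E=\C$, along with a variant based on a disconnected cover of
$\C-\{0,1\}$, is due to Neumann \cite{neumann-working}. In its final form
\cite{neumann} his theorem identifies the variant with $H_3(\PSL(2,\C))$,
and the Rogers dilogarithm with the Cheeger-Chern-Simons class. Goette and
Zickert \cite{goette-zickert} showed that $\ebloch_\C(\C)$ itself is
$H_3(\SL(2,\C))$. By Sah \cite{sah} this is $\Kind(\C)$, where $\Kind$
denotes $K_3$ modulo the subgroup generated by symbols.

Zickert \cite{zickert} then proved $\ebloch_E(F)\cong\Kind(F)$ for number
fields, with $E$ a torsion free extension of $F^*$ by $\Z$. His result holds
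more generally for subfields of $\C$ with $F^*$ the product of a finite and
a free group (see \cite{zickert-poly}), and other fields of characteristic
zero can be reached from these by direct limits. In positive characteristic,
and for rings, what has been available is the Bloch-Wigner sequence of
Suslin \cite{suslin} and its generalizations \cite{hutchinson,
mirzaii-mokari}. These exhibit $\Kind$ as an extension of $\bloch$ by a
torsion group. They do not describe the extension, and for rings with zero
divisors they do not in general determine the torsion group.

Our first result needs no complex embedding. In it $\lambda$ is the
simplicial map given by logarithms of cross-ratios (Sect.~\ref{lambda}).

\begin{theorem}\label{main}
Let $A$ be a field with at least four elements, or a local ring with
infinite residue field. Let $E$ be torsion free and $\exp\colon E\to A^*$
surjective, and let $\mathfrak a$ be the kernel of the surjection
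$\Z[E]\to\Z\times A$ given by the augmentation and by $\exp$. Then there is
an isomorphism
\begin{equation*}
\calL\colon\eprebloch_E(A)\to K_2(\Z[E],\mathfrak a),
\end{equation*}
natural in $(A,E)$, which restricts to an isomorphism
\begin{equation*}
\ebloch_E(A)\cong\Kind(A).
\end{equation*}
The composition $\calL\circ\lambda\colon H_3(\SL(2,A))\to\Kind(A)$ is the
map induced by stabilization.
\end{theorem}

No further field can be included. Over $\F_2$ and $\F_3$ there are no five
term relations, so $\ebloch_E$ is torsion free, while $\Kind$ has order $3$
and $8$ respectively. Taking $E$ free on the set $A^*$, we get an explicit
two term complex, functorial in $A$, with kernel $\Kind(A)$ and cokernel
$K_2(A)$. This is in the spirit of a remark of Jun Yang on motivic complexes
recorded in \cite{neumann-working}. The proof also gives the following.

\begin{corollary}\label{chi injective}
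For every field $F$ with at least four elements and every extension
$0\to\Z\to E\to F^*\to0$, the sequence
\begin{equation*}
0\to E/2\Z\stackrel\chi\longrightarrow\eprebloch_E(F)\to\prebloch(F)\to0
\end{equation*}
is exact, where $\chi(e)=[e,f+1]-[e,f]$.
\end{corollary}

The injectivity of $\chi$ was left open in \cite[\S3]{zickert}.

It remains to ask whether the extended Bloch group still computes the
homology of $\SL(2,F)$. The group $F^*$ acts on this homology through
conjugation by $\GL(2,F)$, and $\lambda$ factors through the coinvariants.
So the most one can hope for is that
\begin{equation}\label{suslin map}
H_3(\SL(2,F))_{F^*}\to\ebloch_E(F)\cong\Kind(F)
\end{equation}
is an isomorphism. Suslin asked whether the map to $\Kind(F)$ is an
isomorphism for all infinite fields \cite[Question 4.4]{sah}; see
\cite{mirzaii-question, mirzaii-torres} for later accounts of the problem.
It is surjective by Hutchinson and Tao \cite{hutchinson-tao}. By Mirzaii
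\cite{mirzaii} it is bijective after inverting $2$, and also when every
element of $F$ is a square. We show that in general the answer is no.

\begin{theorem}\label{negative}
Let $F$ be an infinite finitely generated field, other than a global field
of characteristic $2$. Then the kernel of {\rm(\ref{suslin map})} is not
finitely generated. In particular this holds for $\Q$ and for every number
field.
\end{theorem}

The map also fails to be injective for fields such as $\C(s,t)$ and
$\Q((t))$. We do not know the answer for global fields of characteristic
$2$. Nor do we treat local rings with finite residue field that are not
fields.

\medskip\noindent{\bf Sources.} The computations of
Sect.~\ref{consequences} adapt those of \cite{neumann-working, zickert}, and
for $\SL(2)$ the formula for $\lambda$ is that of \cite{dupont-zickert,
zickert}. Constructing the dilogarithm from a relative $K_2$ is an idea of
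Bloch \cite{bloch}. It is used in \cite{burns} to map a Bloch group to
$\Kind$ modulo torsion, and \cite{freed-neitzke} has a related construction
in differential cohomology. Our reduction to localized polynomial rings is
modelled on the observation of Bhatt and Lurie that $K$-theory is left Kan
extended from smooth algebras \cite[Appendix A]{ehksy}. Residues of
$H_3(\SL(2,F))$ at a valuation were studied, with $2$ inverted, in
\cite{hutchinson-Q, hmm}.

\section{Consequences of the lifted five term relation}\label{consequences}

In this section $A$ is a local ring whose residue field $k$ has at least
four elements, and $\exp\colon E\to A^*$ is surjective with kernel $\Omega$.
We allow torsion in $E$. For a subgroup $N\subset E$ put
\begin{equation*}
\calQ(N,E)=N\otimes E/\langle n\otimes n'+n'\otimes n: n,n'\in N\rangle,
\end{equation*}
and let $\calT(N,E)$ be the kernel of the map $\calQ(N,E)\to\asq E$,
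$n\otimes e\mapsto e\wedge n$.

\begin{lemma}\label{chi}
There is a homomorphism $\chi\colon\calQ(\Omega,E)\to\eprebloch_E(A)$ with
$\nu\chi(\omega\otimes e)=e\wedge\omega$ such that, for all flattenings
$(e,f)$ and all $\omega\in\Omega$,
\begin{equation*}
[e,f+\omega]-[e,f]=\chi(\omega\otimes e),\qquad
[e+\omega,f]-[e,f]=-\chi(\omega\otimes f).
\end{equation*}
\end{lemma}

\begin{proof}
Write $D(e,f)=[e,f+\omega]-[e,f]$. Any three flattenings $(e_0,f_0)$,
$(e_1,f_1)$, $(e_1-e_0,f_2)$ determine a solution of (\ref{five}). Adding
$\omega$ to each of $f_0,f_1,f_2$ leaves its last two terms unchanged, so
\begin{equation*}
D(e_0,f_0)-D(e_1,f_1)+D(e_1-e_0,f_2)=0.
\end{equation*}
The first entries of flattenings are the elements outside the kernel $E_1$
of $E\to k^*$. Since $E_1$ has index at least $3$, every flattening occurs
as $(e_0,f_0)$. Varying $f_0$ alone shows that $D(e,f)$ does not depend on
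$f$, and it is therefore additive in $\omega$. As a function of
$e\in E-E_1$ it is additive wherever this makes sense. Because the index is
at least $3$, such a function extends uniquely to a homomorphism on $E$
\cite[\S3.1]{zickert}, the value at $h\in E_1$ being $D(e+h)-D(e)$. This
defines $\chi$ on $\Omega\otimes E$ and gives the first formula and the
value of $\nu\chi$.

If the $(e_i,f_i)$ satisfy (\ref{five}), then so do $(f_1,e_1)$,
$(f_0,e_0)$, $(e_4,f_4)$, $(e_3,f_3)$, $(e_2,f_2)$. Subtracting the two
relations gives $[e_0,f_0]+[f_0,e_0]=[e_1,f_1]+[f_1,e_1]$ whenever
$e_1-e_0\notin E_1$. As $|k|\ge4$, the element $[e,f]+[f,e]$ is thus
independent of the flattening, and the second formula follows from the
first. Finally, computing $[e+\omega,f+\omega']-[e,f]$ in the two possible
orders gives $\chi(\omega\otimes\omega'+\omega'\otimes\omega)=0$.
\end{proof}

\begin{lemma}\label{change}
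Let $E'\to E$ be a surjection with kernel $N$, and give $E'$ the induced map
to $A^*$.
\begin{enumerate}
\item $\eprebloch_E(A)=\eprebloch_{E'}(A)/\chi(N\otimes E')$, and the
cokernel of $\nu$ is the same for $E'$ as for $E$.
\item The map $\ebloch_{E'}(A)\to\ebloch_E(A)$ is onto, and its kernel is
the image of $\calT(N,E')$ under $\chi$.
\item If $E$ is torsion free then $\calT(N,E')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Flattenings and solutions of (\ref{five}) lift from $E$ to $E'$. So the
kernel of $\eprebloch_{E'}\to\eprebloch_E$ is generated by differences of
flattenings with the same image, and by Lemma \ref{chi} it is
$\chi(N\otimes E')$. The kernel of $\asq E'\to\asq E$ is the image of
$\calQ(N,E')$. A diagram chase now gives (1) and (2). For (3), direct limits
reduce us to finitely generated $E'$. Then $E'=N\oplus E$, and
$\calQ(N,E')=\asq N\oplus(N\otimes E)$ is a direct summand of $\asq E'$.
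\end{proof}

Any two choices of $E$ are dominated by their fibre product over $A^*$.
Hence $\ebloch_E(A)$ is the same for all torsion free $E$. The following
choice is convenient when it is available.

\begin{lemma}\label{order}
Suppose $A^*=\mu\times L$, with $\mu$ cyclic of finite order $w$ and $L$
free abelian. Let $E=\Z\varepsilon\oplus L$, where $\exp\varepsilon$
generates $\mu$. Then $\pi\colon\ebloch_E(A)\to\bloch(A)$ is onto, and its
kernel is the image under $\chi$ of the group $\calT=\calT(\Omega,E)$, whose
order is
\begin{equation*}
\tilde w:=\begin{cases}2w&\text{if $w$ is even,}\\
w&\text{if $w$ is odd.}\end{cases}
\end{equation*}
\end{lemma}

\begin{proof}
Apply Lemma \ref{change} to $E\to A^*$. Here
$\calQ(\Omega,E)=E/\Z(2w\varepsilon)$, and it maps to
$\asq E=\Z/2\oplus L\oplus\asq L$ by $e\mapsto w\,(e\wedge\varepsilon)$. The
kernel consists of the classes of $n\varepsilon$ with $nw$ even.
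\end{proof}

From now on, through Sect.~\ref{proof}, $A$ and $E$ are as in Theorem
\ref{main} unless we say otherwise. By the theorems of Matsumoto and van der
Kallen \cite{vdk}, $K_2(A)$ is the quotient of $\asq A^*$ by the elements
$x\wedge(1-x)$. So Lemma \ref{change} gives an exact sequence
\begin{equation}\label{bloch sequence}
0\to\ebloch_E(A)\to\eprebloch_E(A)\stackrel\nu\longrightarrow\asq E\to
K_2(A)\to0.
\end{equation}

\section{The dilogarithm as a relative class}\label{dilog}

For a ring $S$ let $C(S)$ be the bar complex of the stable elementary group
$\EL(S)$, with its degree zero term omitted. Then
\begin{equation*}
H_1C(S)=0,\qquad H_2C(S)=K_2(S),\qquad H_3C(S)=K_3(S)/\{-1\}K_2(S),
\end{equation*}
the last by \cite[Corollary 5.2]{suslin}. We also need the following
consequence of Quillen's localization and homotopy theorems \cite[Ch.\
V]{weibel}.
\begin{itemize}
\item[($*$)] If $S$ is regular noetherian and $a_1,\dots,a_r\in S$ have
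invertible differences, then $K_*\bigl(S[y,\prod(y-a_i)^{-1}]\bigr)$ is a
free $K_*(S)$-module on $1$ and the classes $\{y-a_i\}\in K_1$.
\end{itemize}

For a torsion free abelian group $M$ let $\Cbar(M)$ be the kernel of the map
$C(\Z[M])\to C(\Z)$ given by the augmentation. It is a natural direct
summand. If $M$ has basis $t_1,\dots,t_r$, then by ($*$) the products of
distinct $\{t_i\}$ form a basis of $K_*(\Z[M])$ over $K_*(\Z)$. Recall that
$K_1(\Z)$ and $K_2(\Z)$ have order $2$, with generators $\{-1\}$ and
$\{-1,-1\}$, and that $\{t,t\}=\{t,-1\}$. Passing to direct limits, we find
for every torsion free $M$ that
\begin{equation}\label{H2}
\asq M\cong H_2\Cbar(M),\qquad a\wedge b\mapsto\{a,b\},
\end{equation}
and that $H_3\Cbar(M)$ is generated by the symbols $\{a,u,v\}$ with $a\in M$
and $u,v\in\pm M$.

\begin{definition}
A \emph{pair} $(S,M)$ is a ring $S$ and a torsion free abelian group $M$
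with a homomorphism $\exp\colon M\to S^*$, not necessarily onto. We let
$\calK(S,M)$ be the third homology of the mapping cone of
$\Cbar(M)\to C(S)$. The elements of $\calK(S,M)$ that come from $H_3C(\Z)$
are called \emph{constants}.
\end{definition}

Thus an element of $\calK(S,M)$ is represented by $(b,a)$, where
$b\in C_3(S)$ and $a\in\Cbar_2(M)$ is a cycle with image $\partial b$. The
group is functorial in the pair, and there is an exact sequence
\begin{equation}\label{cone}
H_3\Cbar(M)\to H_3C(S)\to\calK(S,M)\stackrel\nu\longrightarrow\asq M\to
K_2(S).
\end{equation}

\begin{lemma}\label{relative}
For the pair $(A,E)$ the cone has no homology below degree $3$, and
\begin{equation}\label{K sequence}
0\to\Kind(A)\to\calK(A,E)\stackrel\nu\longrightarrow\asq E\to K_2(A)\to0
\end{equation}
is exact. Moreover $\calK(A,E)\cong K_2(\Z[E],\mathfrak a)$ naturally.
\end{lemma}

\begin{proof}
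The first two claims hold because $K_2(A)$ is generated by symbols and
$H_3\Cbar(E)$ maps onto the subgroup of $H_3C(A)$ generated by symbols.

The map $\Z[E]\to\Z\times A$ is onto, since a flattening $(e,f)$ gives an
element $1-(e)-(f)$ with image $(-1,0)$, and $A$ is additively generated by
units. The map $B\EL(\Z[E])^+\to B\EL(\Z\times A)^+$ of simply connected
spaces is onto on $\pi_2$. Its relative $\pi_3$, which is
$K_2(\Z[E],\mathfrak a)$, therefore equals its relative $H_3$. By the
K\"unneth formula $C(\Z\times A)\to C(\Z)\oplus C(A)$ is a homology
isomorphism in degrees at most $3$. Cancelling the summand $C(\Z)$
identifies the relative $H_3$ with $\calK(A,E)$.
\end{proof}

A flattening in a pair $(S,M)$ is the same as a morphism to $(S,M)$ from the
pair $(S_1,\Z^2)$, where
\begin{equation*}
S_1=\Z[x,x^{-1},(1-x)^{-1}]
\end{equation*}
and the basis $e,f$ of $\Z^2$ maps to $x,1-x$. Likewise a solution of
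(\ref{five}) is a morphism from $(S_2,\Z^5)$, where
\begin{equation*}
S_2=S_1[y,y^{-1},(1-y)^{-1},(x-y)^{-1}]
\end{equation*}
and the basis $e_0,f_0,e_1,f_1,f_2$ maps to $x,1-x,y,1-y,1-y/x$.

\begin{lemma}\label{rigid}
Let $(S,M)$ be $(S_2,\Z^5)$, or $(S_1[M'],\Z^2\oplus M')$ with $M'$ free of
finite rank. Then the kernel of $\nu$ on $\calK(S,M)$ consists of constants.
In the second case the image of $\nu$ is generated by $e\wedge f$.
\end{lemma}

\begin{proof}
By repeated use of ($*$), the $K_*(\Z)$-algebra $K_*(S)$ is generated by
classes of units in $\pm\exp M$. So $K_3(\Z[M])\to K_3(S)$ is onto, and the
first claim follows from (\ref{cone}). In the second case let
$t_1,\dots,t_r$ be a basis of $M'$. A basis of $K_*(S)$ over $K_*(\Z)$ is
given by the products of distinct elements among $\{x\},\{1-x\},\{t_i\}$
that do not involve both $\{x\}$ and $\{1-x\}$. Since $\{x,1-x\}=0$,
comparison with the basis of $K_*(\Z[M])$ shows that the kernel of
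$\asq M\to K_2(S)$ is generated by $e\wedge f$.
\end{proof}

\begin{proposition}\label{L}
There is a class $\ell\in\calK(S_1,\Z^2)$ with $\nu(\ell)=e\wedge f$ whose
images $\ell(e,f)\in\calK(S,M)$ satisfy all lifted five term relations, in
every pair $(S,M)$. It defines a natural homomorphism
\begin{equation*}
\calL\colon\eprebloch_E(A)\to\calK(A,E),\qquad[e,f]\mapsto\ell(e,f),
\end{equation*}
which commutes with $\nu$ and does not depend on the choice of $\ell$.
\end{proposition}

\begin{proof}
Choose any $\ell$ with $\nu(\ell)=e\wedge f$. The sum
$\sum(-1)^i\ell(e_i,f_i)\in\calK(S_2,\Z^5)$ is killed by $\nu$, so it is a
constant $c$. Since $\sum_{i=0}^4(-1)^i=1$, replacing $\ell$ by $\ell-c$
makes the sum vanish. Two classes with the required properties differ by a
constant that vanishes in $\calK(S_2,\Z^5)$. That constant vanishes in
$\calK(A,E)$ too, as (\ref{five}) has a solution in $(A,E)$.
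\end{proof}

The normalization of $\ell$ plays the part of the term $-\pi^2/6$ in
Neumann's dilogarithm. By (\ref{bloch sequence}) and (\ref{K sequence}),
$\calL$ restricts to a map $\ebloch_E(A)\to\Kind(A)$, and $\calL$ is
bijective if and only if this restriction is. By Lemma \ref{change}, whether
this happens does not depend on $E$.

\section{Definition of $\lambda$}\label{lambda}

It is useful to define $\lambda$ on a group larger than $\SL(2,A)$, namely
\begin{equation*}
G=\{(g,d)\in\GL(2,A)\times E:\det g=\exp d\}.
\end{equation*}
Given elements $(g_i,d_i)$ of $G$, let $v_i$ be the first column of $g_i$
and put $\Delta_{ij}=\det(v_i,v_j)$. Call a tuple \emph{generic} if all
$\Delta_{ij}$ with $i<j$ are units, that is, if the $v_i$ give distinct
points of $\mathbb P^1(k)$.

The augmented complex of generic tuples is exact in degrees at most $3$. For
infinite $k$ one cones off a cycle with a new vertex. For $|k|=q$ it is the
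complex of ordered simplices of a join of $q+1$ nonempty discrete sets. Such
a join is Cohen-Macaulay of dimension $q$, so its complex of ordered
simplices is $(q-1)$-connected \cite[Proposition 2.14]{rww}. Thus $H_3(G)$
is computed by $G$-orbits of generic tuples.

Fix a set-theoretic section $\log$ of $\exp$, and for a generic tuple put
\begin{equation}\label{cij}
c_{ij}=\log(\Delta_{ij}/\det g_i)+d_i\qquad(i<j).
\end{equation}
Then $\exp c_{ij}=\Delta_{ij}$, and left multiplication by $(g,d)$ adds $d$
to every $c_{ij}$ and every $d_i$. To a generic $4$-tuple $\sigma$ we attach
the $G$-invariant elements
\begin{equation}\label{ef}
e=c_{03}+c_{12}-c_{02}-c_{13},\qquad f=c_{01}+c_{23}-c_{02}-c_{13}.
\end{equation}
By the Pl\"ucker relation
$\Delta_{03}\Delta_{12}+\Delta_{01}\Delta_{23}=\Delta_{02}\Delta_{13}$ this
is a flattening, and $\exp e$ is the cross-ratio of the four points.

Direct substitution, treating the $c_{ij}$ as independent symbols, verifies
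two identities. First, the flattenings of the five faces of a $5$-tuple
satisfy (\ref{five}). Second,
\begin{equation*}
e\wedge f=\mu_{123}-\mu_{023}+\mu_{013}-\mu_{012},\quad\text{where }
\mu_{ijl}=(c_{ij}-c_{il})\wedge(c_{jl}-c_{il}),
\end{equation*}
and $\mu_{ijl}$ is $G$-invariant. Hence $\sigma\mapsto[e,f]$ defines a
homomorphism
\begin{equation*}
\lambda\colon H_3(G)\to\ebloch_E(A).
\end{equation*}
We use the same letter for its restriction to $H_3(\SL(2,A))$.

Put $\iota(g)=\diag(g,\det g^{-1})$ for $g\in\GL(2)$, and let
\begin{equation*}
\alpha\colon H_3(G)\to H_3(\GL(2,A))\stackrel{\iota_*}\longrightarrow
H_3(\SL(A))\to\Kind(A)
\end{equation*}
be the composition. On $H_3(\SL(2,A))$ it is the stabilization map.

\begin{proposition}\label{compare}
There is an integer $m$, independent of $A$ and $E$, such that
$\alpha=m\,\calL\circ\lambda$.
\end{proposition}

\begin{proof}
We compare the two sides on a universal simplex. For $n\ge1$ let $U_n$ be
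the coordinate ring over $\Z$ of the scheme of generic tuples
$(g_0,\dots,g_n)$ in $\GL(2)$ modulo left multiplication. Let
$V_n\subset U_n$ be the corresponding ring when we remember only the vectors
$v_i$ and the units $\det g_i$. Normalizing $v_0,v_1$ to be the standard
basis shows that $V_n$ is a localization of a polynomial ring over $\Z$ at
one element. The second column of $g_i$ is determined by these data up to a
multiple of $v_i$, so $U_n$ is a polynomial ring in $n+1$ variables over
$V_n$. By ($*$) with $r=0$, the map $B\EL(V_n)^+\to B\EL(U_n)^+$ is a
homotopy equivalence. Therefore $C(U_n)/C(V_n)$ is acyclic.

Let $M_n$ be the group of integer combinations, with coefficient sum zero,
of symbols $c_{ij}$ and $d_i$, where $0\le i<j\le n$ for $c_{ij}$ and
$0\le i\le n$ for $d_i$. Sending these symbols to $\Delta_{ij}$ and
$\det g_i$ makes $(V_n,M_n)$ a pair. With the normalization above,
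$\Delta_{01}=1$ and $v_j=(-\Delta_{1j},\Delta_{0j})$ for $j\ge2$. Thus
\begin{equation*}
V_1=\Z[M_1],\qquad V_2=\Z[M_2],\qquad
(V_3,M_3)=(S_1[M'],\Z^2\oplus M').
\end{equation*}
Here $\Z^2$ is spanned by the elements (\ref{ef}), and $M'$ by the
differences of $c_{02}$, $c_{12}$, $c_{13}$, $d_0,\dots,d_3$ with $c_{01}$.
Omitting an entry of a tuple gives compatible face maps on $U_n$, $V_n$ and
$M_n$. We write $\delta$ for their alternating sum, so that $\delta$ raises
$n$ by one and $\delta\delta=0$.

For $i<j$ the matrix $g_i^{-1}g_j$ has the invertible entry
$\Delta_{ij}/\det g_i$, so its image under $\iota$ lies in $\EL(U_n)$. The
chains
\begin{equation*}
b_n=[\iota(g_0^{-1}g_1)|\cdots|\iota(g_{n-1}^{-1}g_n)]\in C_n(U_n)
\end{equation*}
satisfy $\partial b_n=\delta b_{n-1}$, where $b_0=0$. Starting with
$b_0'=h_0=0$, we construct $b_n'\in C_n(V_n)$ and $h_n\in C_{n+1}(U_n)$ with
\begin{equation}\label{homotopy}
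\partial b_n'=\delta b_{n-1}',\qquad b_n-b_n'=\partial h_n+\delta h_{n-1}.
\end{equation}
Indeed, the equations for $n-1$ give
$\partial(b_n-\delta h_{n-1})=\delta b'_{n-1}$, which lies in $C(V_n)$. By
acyclicity $b_n-\delta h_{n-1}=b_n'+\partial h_n$ for some $b_n'$ and $h_n$,
and both equations follow.

Since $V_n=\Z[M_n]$ for $n\le2$, we can form $\delta b_2'$ in
$C_2(\Z[M_3])$. It is a cycle, because
$\partial\delta b_2'=\delta\delta b_1'=0$. Its augmentation is an
alternating sum of four equal terms, so it lies in $\Cbar_2(M_3)$. Hence
\begin{equation*}
\beta=(b_3',\delta b_2')
\end{equation*}
defines a class in $\calK(V_3,M_3)$. Moreover
$\delta\beta=(\partial b_4',0)$ is zero in $\calK(V_4,M_4)$.

By Lemma \ref{rigid}, $\nu(\beta)=m\,(e\wedge f)$ for some integer $m$, and
$\beta=m\,\ell(e,f)+c$ with $c$ a constant. Apply $\delta$ to this equation.
The term $\delta\ell(e,f)$ is a lifted five term relation, and $\delta c=c$,
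so $c$ vanishes in $\calK(V_4,M_4)$.

By (\ref{cij}), an orbit $\sigma$ of generic $(n+1)$-tuples in $G$ gives a
ring map $U_n\to A$ and a morphism $(V_n,M_n)\to(A,E)$, compatibly with
faces. Denote the induced maps by $\sigma^*$. Generic $5$-tuples exist, so
$c$ vanishes in $\calK(A,E)$. For a $3$-cycle $z=\sum n_j\sigma_j$ we
therefore have
\begin{equation*}
m\,\calL\lambda(z)=\sum n_j\sigma_j^*\beta
=\Bigl(\sum n_j\sigma_j^*b_3',\,0\Bigr)
=\Bigl(\sum n_j\sigma_j^*b_3,\,0\Bigr)=\alpha(z).
\end{equation*}
The middle equalities use (\ref{homotopy}) and the fact that the terms
$\delta b_2'$ and $\delta h_2$ cancel over a cycle.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first recall what we need about the classical Bloch group.

\begin{theorem}[Quillen; Hutchinson {\cite[Corollary 3.9 and
\S7]{hutchinson}}]\label{finite}
Let $q\ge4$ be a power of the prime $p$. The group
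$\Kind(\F_q)=H_3(\SL(\F_q))$ is cyclic of order $q^2-1$, and
$H_3(\SL(2,\F_q))$ maps onto it, bijectively after inverting $p$. The group
$\bloch(\F_q)$ has order $(q+1)/2$ if $q$ is odd and $q+1$ if $q$ is even.
\end{theorem}

\begin{theorem}[\cite{nesterenko-suslin, suslin}; {\cite[\S1, \S3 and
Theorem 5.1]{mirzaii-mokari}}]\label{BW}
Let $A$ be a local ring with infinite residue field.
\begin{enumerate}
\item $H_n(\GL(n,A))\to H_n(\GL(A))$ is bijective, and $H_n(\GL(n,A))$ is
generated by the image of $H_n(\GL(n-1,A))$ together with the products of
$n$ classes from $H_1(A^*)$ in the diagonal subgroup.
\item There is a homomorphism $\rho\colon H_3(\GL(3,A))\to\bloch(A)$ which
vanishes on the homology of the diagonal subgroup and is the cross-ratio map
on $H_3(\GL(2,A))$. Its restriction to $H_3(\SL(A))$ induces a surjection
$s\colon\Kind(A)\to\bloch(A)$.
\item If $A$ is a domain with a finite number $w$ of roots of unity, then
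$\Ker s$ has order $\tilde w$.
\end{enumerate}
\end{theorem}

If a prime divided $m$, then by Proposition \ref{compare} and Theorem
\ref{finite} every group $\Z/(q^2-1)$ with $q\ge4$ would be divisible by
that prime. This is false, so $m=\pm1$. The identification (\ref{H2}) is
only canonical up to a universal sign, and reversing the sign replaces
$\ell$ by $-\ell$. We fix the sign so that
\begin{equation}\label{L lambda}
\alpha=\calL\circ\lambda.
\end{equation}
This is the last assertion of Theorem \ref{main}. It remains to show that
$\calL$ is bijective.

\begin{lemma}\label{onto}
If $A$ has infinite residue field, then $\alpha\colon H_3(G)\to\Kind(A)$ is
onto and $s\circ\alpha=\pi\circ\lambda$.
\end{lemma}

\begin{proof}
The map $g\mapsto\diag(\det g^{-1},g)$ gives a surjection
$H_3(\GL(A))\to H_3(\SL(A))$, which agrees with $\iota_*$ on
$H_3(\GL(2,A))$. It sends a product of three diagonal classes to the image
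of an element of $H_3\Cbar(\Z^3)$, and hence to zero in $\Kind(A)$. By
Theorem \ref{BW}(1), $H_3(\GL(2,A))$ maps onto $\Kind(A)$.

Now compare the Hochschild-Serre spectral sequences of $G\to E$ and of
$\det\colon\GL(2,A)\to A^*$. Both maps have the perfect kernel $\SL(2,A)$,
so $E^2_{2,1}=0$. The terms $E^2_{0,3}$ and $E^2_{1,2}$ consist of permanent
cycles, and the comparison map is onto on them since $E\to A^*$ is onto. So
$H_3(\GL(2,A))$ is generated by the images of $H_3(G)$ and $H_3(\GL(1,A))$.
But $\iota(\diag(a,1))$ is conjugate in $\SL(3,A)$ to
$\iota(\diag(a,a^{-1}))$, by a matrix independent of $a$. So the second
image contributes nothing beyond that of $\SL(2,A)\subset G$, and $\alpha$
is onto.

By Theorem \ref{BW}(1), the diagonal subgroup of $\GL(2,A)$ maps onto
$H_i(\GL(2,A))$ for $i\le2$, and the map is split for $i=1$. By the
K\"unneth formula, the kernel of the projection
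$H_3(\GL(2,A)\times A^*)\to H_3(\GL(2,A))$ therefore comes from diagonal
matrices. The maps induced by $\iota$ and by the standard inclusion differ
by elements of this kernel, so they have the same composition with $\rho$.
That composition is the cross-ratio map, which on $H_3(G)$ is
$\pi\circ\lambda$.
\end{proof}

\begin{proposition}\label{count}
Suppose that $A$ is a finite field with at least four elements, or a local
domain with infinite residue field such that $A^*$ is the product of a
finite group and a free abelian group. Then $\calL$ is bijective. For the
group $E$ of Lemma \ref{order}, $\chi$ is injective on $\calQ(\Omega,E)$.
\end{proposition}

\begin{proof}
We may take $E$ as in Lemma \ref{order}. The kernel of $\chi$ lies in
$\calT$, so the last claim amounts to $|\chi(\calT)|=\tilde w$.

For $A=\F_q$ we have
$|\ebloch_E(A)|=|\chi(\calT)|\cdot|\bloch(A)|\le\tilde w\,|\bloch(A)|=q^2-1$.
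By (\ref{L lambda}), $\calL$ maps $\ebloch_E(A)$ onto a group of order
$q^2-1$. Both claims follow.

In the other case let $H$ be the image of $\lambda$. By Lemma \ref{onto},
$\calL(H)=\Kind(A)$, and $s\calL=\pi$ on $H$. Hence $\calL$ maps
$H\cap\Ker\pi$ onto $\Ker s$, which has order $\tilde w$. But
$\Ker\pi=\chi(\calT)$ has order at most $\tilde w$. It follows that
$\Ker\pi$ has order $\tilde w$, lies in $H$, and maps bijectively to
$\Ker s$. Since $\pi(H)=s(\Kind(A))=\bloch(A)$, we get $H=\ebloch_E(A)$.
Thus $\calL$ induces bijections on $\Ker\pi$ and on the quotient by it.
\end{proof}

For a general local ring there is no such count, and we use a resolution
instead.

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Let $A$ have infinite residue field $k$. Consider the forgetful functor from
local rings with a local homomorphism to $k$ to sets over $k$. It has a left
adjoint, which sends $X\to k$ to the localization of the polynomial ring
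$\Z[X]$ at the kernel of $\Z[X]\to k$. The associated comonad gives an
augmented simplicial ring $A_\bullet\to A$. Each $A_n$ is a localized
polynomial ring over $\Z$ with residue field $k$. By unique factorization
$A_n^*$ is the product of $\{\pm1\}$ and a free abelian group, so
Proposition \ref{count} applies to $A_n$. We take $E_n$ and $E$ to be the
free abelian groups on the sets $A_n^*$ and $A^*$.

As an augmented simplicial set over $k$, the resolution $A_\bullet\to A$ has
a contraction, given by the unit of the adjunction. Whether a matrix is
invertible depends only on its image over $k$. So $A_\bullet^*\to A^*$ and
$\GL(r,A_\bullet)\to\GL(r,A)$ inherit contractions. The first of these shows
that $\Cbar_j(E_\bullet)\to\Cbar_j(E)$ is a resolution for each $j$. As a
set, $\SL(r,\cdot)$ is a natural retract of $\GL(r,\cdot)$. So, letting
$r\to\infty$, the second shows that $C_j(A_\bullet)\to C_j(A)$ is a
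resolution for each $j$.

The cone for $(A,E)$ is therefore quasi-isomorphic to the total complex of
the cones for the $(A_n,E_n)$. By Lemma \ref{relative} these have no
homology below degree $3$. Hence
\begin{equation*}
\calK(A_1,E_1)\stackrel{\partial_0-\partial_1}{\longrightarrow}
\calK(A_0,E_0)\to\calK(A,E)\to0
\end{equation*}
is exact, where $\partial_0,\partial_1$ are the face maps. Since $\calL$ is
onto for $A_0$, it is onto for $A$.

The map $E_0\to E\times_{A^*}A_0^*$ is onto. Indeed $E_0\to E$ is onto, and
for $u\in\Ker(A_0^*\to A^*)$ the element $(u)-(1)$ maps to $(0,u)$. So every
flattening lifts from $(A,E)$ to $(A_0,E_0)$. Suppose $\calL(\xi)=0$, and
lift $\xi$ to $\xi_0\in\eprebloch_{E_0}(A_0)$. By the exact sequence and the
surjectivity of $\calL$ for $A_1$, we have
$\calL(\xi_0)=\calL((\partial_0-\partial_1)\xi_1)$ for some
$\xi_1\in\eprebloch_{E_1}(A_1)$. Injectivity for $A_0$ gives
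$\xi_0=(\partial_0-\partial_1)\xi_1$, and so $\xi=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chi injective}]
We show that $\chi$ is injective on $\calQ(\Omega,E)$ for every surjection
$E\to F^*$. For $\Omega=\Z$ this group is $E/2\Z$, and the rest of the
sequence is exact by Lemma \ref{change}.

By direct limits we may assume that $F$ is finitely generated. Then $F^*$ is
the product of a finite group and a free abelian group, and the claim holds
for the group $E_0$ of Lemma \ref{order} by Proposition \ref{count}. Choose
a free abelian group $E'$ mapping onto $E\times_{F^*}E_0$, and let
$\Omega'=\Ker(E'\to F^*)$. For a subgroup $N\subset\Omega'$, passing from
$E'$ to $E'/N$ divides the source of $\chi$ by the image of $N\otimes E'$,
and divides the target by $\chi(N\otimes E')$. When $E'/N=E_0$, the map
$\nu\chi$ is injective on $\calQ(N,E')$ by Lemma \ref{change}(3). So $\chi$
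is injective for $E'$, and hence for its quotient $E$.
\end{proof}

\section{Proof of Theorem \ref{negative}}

Let $v$ be a discrete valuation on $F$, with valuation ring $\calO$, residue
field $k$ and uniformizer $t$. Put $\tau=\diag(1,t)$ and
\begin{equation*}
G_0=\SL(2,\calO),\qquad G_1=\tau G_0\tau^{-1},\qquad\Gamma=G_0\cap G_1.
\end{equation*}
Then $\Gamma$ is the inverse image in $G_0$ of the upper triangular group
$B\subset\SL(2,k)$, and $\SL(2,F)=G_0*_\Gamma G_1$ \cite[II.1.4]{serre}. By
excision we get a residue map
\begin{equation*}
r\colon H_3(\SL(2,F))\to H_3(\SL(2,F),G_1)\cong H_3(G_0,\Gamma).
\end{equation*}
Let $T$ denote the diagonal subgroup of $\SL(2)$. If $y$ is a $3$-chain in
$G_0$ whose boundary lies in $T(\calO)$, then, since $\tau$ centralizes $T$,
\begin{equation}\label{double}
z(y)=y-\tau y\tau^{-1}\quad\text{is a cycle, and}\quad r(z(y))=[y].
\end{equation}
We use these cycles in two ways.

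\begin{proposition}\label{geometric}
Suppose $v$ is trivial on an infinite subfield $k_0$. Then there is a
homomorphism from the kernel of {\rm(\ref{suslin map})} to the exterior
square $\Lambda^2(k^*/k^{*2})$ whose image contains $x\wedge(1-x)$ for every
$x\in k_0-\{0,1\}$.
\end{proposition}

\begin{proof}
Let $\eta$ be the composition
\begin{equation*}
H_3(\SL(2,F))\to H_2(\Gamma)\to H_2(k^*)=\Lambda^2k^*\to
\Lambda^2(k^*/k^{*2}).
\end{equation*}
The first map is the Mayer-Vietoris boundary, that is, $r$ followed by the
connecting map. The second is given by the upper left entry. Conjugation by
$\diag(u,1)$ with $u\in\calO^*$ clearly preserves $\eta$. Conjugation by
$\bigl(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\bigr)$ exchanges $G_0$
and $G_1$, which changes the sign of the boundary, and it acts on the
quotient $k^*$ of $\Gamma$ by inversion. As the target has exponent $2$,
this conjugation also preserves $\eta$. So $\eta$ is $F^*$-invariant.

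In the universal central extension of $\SL(2,k_0)$, lifts of
$\diag(a,a^{-1})$ and $\diag(b,b^{-1})$ have commutator
$c(a,b)c(b,a)^{-1}$, where $c$ is Steinberg's cocycle, and $c(a,1-a)=1$
\cite[\S\S6--7]{steinberg}. Hence a cycle in $T(k_0)$ representing
$x\wedge(1-x)\in H_2(T(k_0))$ bounds a chain $y$ in $\SL(2,k_0)$. By
(\ref{double}), $\eta(z(y))=x\wedge(1-x)$.

The cycle $z(y)$ is defined over $k_0[t,t^{-1}]$ and vanishes when we set
$t=1$. By ($*$) its stable class comes from $\{t\}K_2(k_0)$, so it is zero
in $\Kind(F)$.
\end{proof}

Taking $k=k_0=\C(s)$ and $x=s$, or $k=k_0=\Q$ and $x=3$, gives the examples
$\C(s,t)$ and $\Q((t))$.

\begin{proof}[Proof of Theorem \ref{negative} when $F$ is not a global field]
The field $F$ is separable, of positive transcendence degree, over a global
field $k_0$. (Take $k_0=\Q$, or $k_0=\F_p(s)$ with $s\notin F^p$.) So $F$ is
the function field of a $k_0$-variety that is \'etale over an affine space.
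A component of the inverse image of a general $k_0$-rational hyperplane
gives a discrete valuation, trivial on $k_0$, whose residue field $k$ is
finitely generated and separable over $k_0$. The map from $k_0^*/k_0^{*2}$
to $k^*/k^{*2}$ then has finite kernel. Let $V$ be its image.

Let $W\subset V$ be a finite subgroup. All but finitely many places of $k_0$
give, by reducing the valuation modulo $2$, a linear form on $V$ that
vanishes on $W$. Take two such valuations $v_1,v_2$, and choose $x\in k_0$
with $v_1(x)=v_2(1-x)=1$. Then $v_1\wedge v_2$ is nonzero on $x\wedge(1-x)$,
so this element is not in $\Lambda^2W$. Thus the elements $x\wedge(1-x)$
span an infinite group of exponent $2$, and Proposition \ref{geometric}
applies.
\end{proof}

For global fields $\Lambda^2k^*$ vanishes, and we have to use $r$ itself.

\begin{lemma}\label{theta}
Suppose $k$ is finite of order $q\equiv1\pmod4$. Then there is a unique
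nonzero homomorphism $\theta\colon H_3(\SL(2,k),B)\to\Z/2$, and the
composition
\begin{equation*}
\theta_0\colon H_3(\SL(2,F))\stackrel r\longrightarrow H_3(G_0,\Gamma)\to
H_3(\SL(2,k),B)\stackrel\theta\longrightarrow\Z/2
\end{equation*}
is nonzero.
\end{lemma}

\begin{proof}
At the prime $2$ the group $B$ has the homology of the cyclic group $T(k)$
of order $q-1$. So, again at $2$, the group $H_3(\SL(2,k),B)$ is the
cokernel of a map $\Z/(q-1)\to H_3(\SL(2,k))=\Z/(q^2-1)$. It is cyclic and
nontrivial, which gives $\theta$.

Let $N\subset\SL(2)$ be the monomial subgroup. The index of $N(k)$ in
$\SL(2,k)$ is $q(q+1)/2$, which is odd. So $\theta$ is nonzero on the image
of $H_3(N(k))$, and hence on that of $H_3(N(k),T(k))$. By (\ref{double}) it
suffices to show that $H_3(N(\calO),T(\calO))\to H_3(N(k),T(k))$ is onto.

We have $H_3(N,T)=H_2(N;\Z^-)$, where $N$ acts on $\Z^-$ through the sign
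character of $N/T=\Z/2$. Consider the spectral sequence
\begin{equation*}
E^2_{ij}=H_i(\Z/2;H_j(T)\otimes\Z^-)\Rightarrow H_{i+j}(N;\Z^-).
\end{equation*}
The action on $H_1(T)\otimes\Z^-$ is trivial, so $E^2_{0,1}=T$ and
$E^2_{1,1}=T/T^2$. Over $k$ we have $E^2_{0,2}=0$, as $T(k)$ is cyclic. The
differential from $E^2_{2,0}=\Z/2$ to $E^2_{0,1}=k^*$ has image $\{\pm1\}$.
To see this, compare with the subgroup $\Z/4$ generated by
$\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$, for which
$H_1(\Z/4;\Z^-)=0$. Hence $H_2(N(k);\Z^-)$ is a quotient of
$E^2_{1,1}=k^*/k^{*2}$. The corresponding term $\calO^*/\calO^{*2}$ over
$\calO$ consists of permanent cycles and maps onto it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative} for global fields of
characteristic not $2$]
The group $\Kind(F)$ is finitely generated \cite[Ch.\ VI]{weibel}. So it is
enough to show that $H_3(\SL(2,F))_{F^*}$ is not. Suppose it were generated
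by the images of $x_1,\dots,x_n\in H_3(\SL(2,F))$.

By Suslin's theorem, $K_3$ of a separable closure $F^s$ is $2$-divisible
\cite[VI.1]{weibel}, and hence so is its quotient $H_3(\SL(F^s))$. We can
therefore find a finite separable extension $L$ of $F$ containing
$\sqrt{-1}$, and a finite set $\Sigma$ of places of $F$, with two
properties. First, each $x_i$ is represented by a cycle over the ring of
$\Sigma$-integers of $F$. Second, these cycles become divisible by $2$ in
$H_3(\SL(R))$, where $R$ is the ring of $\Sigma$-integers of $L$.

Choose a finite place $v\notin\Sigma$, of odd residue characteristic, that
splits completely in $L$. Then reduction modulo $v$ extends to a
homomorphism $R\to k$, and $|k|\equiv1\pmod4$. The reduction of $x_i$ is
divisible by $2$ in $H_3(\SL(k))$. By Theorem \ref{finite} it is divisible
by $2$ in $H_3(\SL(2,k))$, and so $\theta_0(x_i)=0$.

Put $\theta_1=\theta_0\circ\tau_*$. The class $\tau_*x_i$ comes from $G_1$,
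so $\theta_1(x_i)=0$ as well. By the uniqueness of $\theta$, the group
$\calO^*$ preserves both $\theta_0$ and $\theta_1$. Squares act trivially on
$H_3(\SL(2,F))$, so $t$ exchanges $\theta_0$ and $\theta_1$. Thus
$\theta_0+\theta_1$ is $F^*$-invariant. It vanishes on the $x_i$, so it is
zero. But then $\theta_0=\theta_1$ is itself $F^*$-invariant and vanishes on
the $x_i$. Hence $\theta_0=0$, contradicting Lemma \ref{theta}.
\end{proof}

\end{document}
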